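# Covering semidefinite programs have no width-independent parallel solver unless EXP = PSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive linear programs and packing semidefinite programs (SDPs) can be approximated in polylogarithmic parallel depth. Whether the same holds for mixed packing–covering SDPs has been open since 2012, and the two claimed solutions contain errors. We answer the question negatively, assuming EXP ≠ PSPACE. Even pure covering SDPs with rank-one matrices and polynomial width are P-hard to approximate within $2^{(\log N)^{1-\delta}}$, under polylogarithmic-space reductions. We also give a solver for all mixed instances that takes $\tilde O(\min(n,d)^{1/3})$ iterations at constant accuracy, with no dependence on the width. It takes polylogarithmically many iterations when the covering matrices commute. Both directions come from reading a covering constraint as a lower bound on a least-squares energy, the quantity that drives the $\ell_p$-regression algorithm of Ene, Nguyen and Vladu.

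## 1. Introduction

Let $P_1,\dots,P_d$ and $C_1,\dots,C_d$ be two families of positive semidefinite matrices of dimension at most $n$, with every $P_i\ne0$. Write $P(x)=\sum_i x_iP_i$ and $C(x)=\sum_i x_iC_i$. The *mixed packing–covering SDP* is

$$x\ge0,\qquad P(x)\preceq I,\qquad C(x)\succeq I. \tag{1}$$

An *$\varepsilon$-solver* either correctly reports that (1) is infeasible, or returns $x\ge 0$ with $P(x)\preceq I$ and $C(x)\succeq(1-\varepsilon)I$. The *width* is $\rho=\max_i\|C_i\|/\|P_i\|$. An instance is *pure covering* if the $P_i$ are scalars, and *pure packing* if the $C_i$ are scalars.

A *width-independent parallel solver* is a uniform parallel $\varepsilon$-solver of depth $\mathrm{poly}(\log s,\log(2+\rho),1/\varepsilon)$ on inputs of bit length $s$. The open problem is whether one exists.

### Previous results

- **Solved cases.** Such solvers exist for positive LPs [LN93, You01, MRWZ16] and for pure packing SDPs [JY11, ALO16, PTZ16]. For pure packing and covering LPs, Diakonikolas and Kornowski [DK26] recently reached depth $\tilde O(1/\varepsilon)$.
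- **Two flawed solutions.** Jain and Yao [JY12] proposed a solver for diagonal $C_i$, but its analysis relies on a false monotonicity claim (see [JLLPT20]). Jambulapati, Lee, Li, Padmanabhan and Tian [JLLPT20] claimed the general case. Their arXiv version now withdraws the iteration bound and calls the question "an important open problem". They believe their analysis can be repaired to give $d\cdot\mathrm{poly}(\log(nd\rho),1/\varepsilon)$ iterations.
- **Current status.** The problem is posed in [PTZ16, MRWZ16]. It is recorded as open, even for pure covering, in [JLM+23] and in September 2026 in [Ovs26, §5.5.2]. The paper [JLM+23] treats proportional packing and covering matrices, with polynomial dependence on their ratio.
- **General upper bounds.** Classical interior-point methods take $\tilde O(\sqrt{n+d})$ iterations. The barrier of Song and Zhang [SZ26] gives $\tilde O(\sqrt d)$. Both depend logarithmically on $1/\varepsilon$.
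- **Hardness.** Solving positive LPs *exactly* is P-complete [TX98]. Approximating *general* LPs is P-hard [Ser91], even for a fixed polyhedron if polylogarithmic-space reductions are allowed [KRR16]. We know of no previous hardness result for constant-factor approximation of a positive SDP in parallel.

### New results

For $v_1,\dots,v_d\in\mathbb Z^n$ define

$$\mathrm{cov}(v)=\min\Big\{\sum_i x_i:\ x\ge0,\ \sum_i x_iv_iv_i^\top\succeq I\Big\}.$$

This is also the E-optimal design problem. An integer instance has *size $N$* if its dimensions and the absolute values of its entries are at most $N$. Let $\mathsf{polyL}=\bigcup_k\mathsf{DSPACE}(\log^k n)$.

**Theorem 1.** Fix $\delta\in(0,1)$. On instances of size $N$, it is $\mathsf P$-hard under polylogarithmic-space many-one reductions to distinguish

$$\mathrm{cov}(v)\le 2^{-(\log N)^{1-\delta}}\qquad\text{from}\qquad 1\le \mathrm{cov}(v)\le2 .$$

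**Corollary 2.** Suppose there is a width-independent parallel solver, even one restricted to $\varepsilon=1/2$ and to rank-one pure covering instances. Then $\mathsf P\subseteq\mathsf{polyL}$, and hence $\mathsf{EXP}=\mathsf{PSPACE}$. Conversely, if $\mathsf P\subseteq\mathsf{polyL}$, then (1) has a width-independent parallel solver with quasi-polynomial work.

So the existence of such a solver is equivalent to a collapse of complexity classes. The same construction applies to regression.

**Theorem 3.** Fix $\delta\in(0,1)$ and a rational $p\in[1,3/2)$, and let $p'\in(3,\infty]$ be the dual exponent. On instances of size $N$, approximating either

$$\min\{\|w\|_p:Aw=b\}\qquad\text{or}\qquad\min_y\|By-c\|_{p'}$$

within a factor $2^{(\log N)^{1-\delta}}$ is $\mathsf P$-hard under polylogarithmic-space reductions.

For the positive result, an *iteration* consists of $O(1)$ matrix exponentials, inverses and products, and $O(d)$ trace inner products computed in parallel. We count iterations in exact real arithmetic.

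**Theorem 4.** For $0<\varepsilon\le1/2$, there is a deterministic $\varepsilon$-solver for (1) that takes

$$O\big(\min(n,d)^{1/3}\,\varepsilon^{-5}\log^3(nd/\varepsilon)\big)$$

iterations. If the $C_i$ commute, the same algorithm takes $O(\varepsilon^{-6}\log^4(nd/\varepsilon))$ iterations.

At constant accuracy, this lowers the exponent of $d$ in the iteration count from $1/2$ to $1/3$. The second bound gives the polylogarithmic iteration count sought in [JY12], with a worse dependence on $\varepsilon$ than was claimed there.

## 2. Energy and covering

Write $\langle A,B\rangle=\operatorname{tr}(A^\top B)$. For $Q\succ0$ and $W\succeq0$ with $\operatorname{tr}W=1$, define the *energy*

$$\mathcal E_W(Q)=\frac1{\langle W,Q^{-1}\rangle}=\min\big\{\langle Q,VV^\top\rangle:\ \langle W^{1/2},V\rangle=1\big\}. \tag{2}$$

The second equality is Cauchy–Schwarz applied to $Q^{-1/2}W^{1/2}$ and $Q^{1/2}V$. The minimum is attained at $V=\mathcal E_W(Q)\,Q^{-1}W^{1/2}$.

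Take $W=bb^\top$ for a unit vector $b$, and $Q=\sum_i x_ia_ia_i^\top$. Then (2) is the weighted least-squares value

$$\min_{\langle b,y\rangle=1}\ \sum_i x_i\langle a_i,y\rangle^2 .$$

Ene, Nguyen and Vladu [ENV25], building on [CKMST11, EV19], solve regression by maximizing such an energy over the weights $x$. They raise the weights monotonically, keep the invariant that the gain in energy pays for the growth of the norm of $x$, and average the least-squares solutions of the well-behaved iterations.

This same energy is the largest $\tau$ for which $Q\succeq\tau bb^\top$. So the dual problem of reweighted least squares is a covering SDP, a connection that goes back to Elfving [Elf52] in experimental design. We use it in both directions. Sections 3 and 4 build a hard regression problem and turn it into a covering SDP. Section 5 carries the invariant and the averaging argument over to (1).

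The hardness construction also borrows line-by-line checking of low-degree polynomials from interactive proofs [LFKN92, GKR15], commutator programs from [Bar89, BC92], and uncomputation from [Ben73]. The obstacle to using an interactive proof directly is that $vv^\top$ does not see the sign of $v$, so every proof step can also be used backwards. We overcome this by making each step a *bijection* on local claims.

## 3. A reversible program on multilinear polynomials

We reduce from the NAND circuit value problem, which is $\mathsf P$-complete under logspace reductions [GHR95]. After padding, an instance has $S=2^m$ gates, with values

$$\beta_0=0,\qquad \beta_k=1-\beta_{a(k)}\beta_{b(k)}\quad(1\le k<S),$$

where $a(k),b(k)<k$. It *accepts* if $\beta_{S-1}=1$. We may assume that $m$ exceeds any fixed constant.

Let $q\ge5$ be prime and let $\mathbb F=\mathbb F_q$. Identify each index $k$ with its binary expansion in $\{0,1\}^m\subset\mathbb F^m$. Let $\mathcal M$ be the space of multilinear polynomials in $z_1,\dots,z_m$ over $\mathbb F$. Let $\chi_k\in\mathcal M$ equal $1$ at $k$ and $0$ on the rest of $\{0,1\}^m$.

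For $c\in\{0,1\}$, let $\Pi_{j,c}:\mathcal M\to\mathcal M$ substitute $z_j=c$. These maps are linear and idempotent, and those with different $j$ commute.

A *configuration* is a tuple $(F,G,X,Y)\in\mathcal M^2\times\mathbb F^2$. We allow the following instructions, where $\lambda\in\mathbb F$. Each instruction is assigned a *direction*.

| Type | Instruction | Direction |
|---|---|---|
| I | $F\mathrel{+}=\lambda\Pi_{j,c}G$, or $G\mathrel{+}=\lambda\Pi_{j,c}F$ | $j$ |
| II | $X\mathrel{+}=\lambda G$, or $Y\mathrel{+}=\lambda G$; used only when $G$ is constant | $1$ |
| III | $F\mathrel{+}=(1-XY)\chi_k$ | $1$ |

**Lemma 5.** There is a program of length $T=O(2^mm^4)$ that starts from the zero configuration and ends with $X=\beta_{S-1}$. Its length does not depend on $q$, and it can be generated from the circuit in space $\mathrm{poly}(m,\log q)$.

*Proof.* Fix $a\in\{0,1\}^m$. We first implement the operation $G\mathrel{+}=\lambda F(a)$.

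Let $\mathcal R$ be the commutative unital $\mathbb F$-algebra generated by $\Pi_{1,a_1},\dots,\Pi_{m,a_m}$. For $r\in\mathcal R$, the matrices

$$U^+(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad U^-(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix}$$

act on $(F,G)^\top$. Each $U^\pm(\lambda\Pi_{j,a_j})$ is a type I instruction. For an idempotent $E\in\mathcal R$ we have

$$h_E:=U^-(-E/2)\,U^+(E)\,U^-(E)\,U^+(-E/2)=\begin{pmatrix}1+E&0\\0&1-E/2\end{pmatrix}.$$

Since $E^2=E$, it suffices to check this identity at $E=0$ and $E=1$. We also have $(1+E)(1-E/2)=1$ and $(1+E)^2=1+3E$. Hence, for any $E'\in\mathcal R$,

$$U^+(\lambda EE')=h_E\,U^+(\lambda E'/3)\,h_E^{-1}\,U^+(-\lambda E'/3),$$

$$U^-(\lambda EE')=h_E^{-1}\,U^-(\lambda E'/3)\,h_E\,U^-(-\lambda E'/3).$$

Each right-hand side is a product of ten matrices of the form $U^\pm(\mu E)$ or $U^\pm(\mu E')$, with $\mu\in\mathbb F$.

Split the product $\prod_j\Pi_{j,a_j}$ into halves recursively. This writes $U^-(\lambda\prod_j\Pi_{j,a_j})$ as at most $10^{\lceil\log_2m\rceil}=O(m^4)$ instructions. That matrix is the operation $G\mathrel{+}=\lambda F(a)$.

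When $G=0$, we can now perform $X\mathrel{+}=\lambda F(a)$ by the sequence

$$G\mathrel{+}=F(a);\qquad X\mathrel{+}=\lambda G;\qquad G\mathrel{-}=F(a).$$

The same works for $Y$. For $k=1,\dots,S-1$, run

$$X\mathrel{+}=F(a(k));\quad Y\mathrel{+}=F(b(k));\quad F\mathrel{+}=(1-XY)\chi_k;\quad X\mathrel{-}=F(a(k));\quad Y\mathrel{-}=F(b(k)).$$

The polynomial $\chi_k$ vanishes at $a(k)$ and $b(k)$. By induction, the configuration after round $k$ is therefore $(\sum_{i\le k}\beta_i\chi_i,0,0,0)$. Finish with $X\mathrel{+}=F(S-1)$.

Generating this program needs only counters, field arithmetic and a recursion stack of depth $O(\log m)$. It does not need the gate values. ∎

## 4. Hardness

### 4.1 The matrix

Assume $q\ge T+3$ and put $N=q^{m+6}$. Let $c_t=(F_t,G_t,X_t,Y_t)$ be the configuration after $t$ instructions, viewed as a map $\mathbb F^m\to\mathbb F^4$. The maps $c_t$ appear only in the analysis.

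A *line of direction $j$* is obtained by fixing all coordinates except $z_j$, which parametrizes it. The $q^{m-1}$ lines of each direction partition $\mathbb F^m$.

A *claim* on a line $\ell$ is a map $\gamma=(f,g,X,Y):\ell\to\mathbb F^4$ in which $f,g$ are affine and $X,Y$ are constant. There are $q^6$ claims on $\ell$, and two distinct claims agree at no more than one point. By multilinearity, $c_t|_\ell$ is a claim.

Suppose $\ell$ has the direction of instruction $t$. Define a map $\pi_{t,\ell}$ on claims according to the type of that instruction:

- **Type I:** $f\mathrel{+}=\lambda g(c)$, or $g\mathrel{+}=\lambda f(c)$.
- **Type II:** $X\mathrel{+}=\lambda g(0)$, or $Y\mathrel{+}=\lambda g(0)$.
- **Type III:** $f\mathrel{+}=(1-XY)\chi_k|_\ell$.

Each of these adds to one component a function of the other components, and each agrees with the instruction on the actual run. Therefore

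$$\pi_{t,\ell}\ \text{is a bijection, and}\quad \pi_{t,\ell}(c_{t-1}|_\ell)=c_t|_\ell. \tag{3}$$

Let $\Omega=\{0,\dots,T\}\times\mathbb F^m\times\mathbb F^4$. We work in the real vector space with orthonormal basis $e_*$ and $\{e_\omega\}_{\omega\in\Omega}$. Put

$$[t,\ell,\gamma]=\sum_{z\in\ell}e_{(t,z,\gamma(z))}.$$

The matrix $A$ has four kinds of columns.

1. **Start:** $qe_*-[0,\ell,0]$, for each line $\ell$ of direction $1$.
2. **Step:** $[t-1,\ell,\gamma]-[t,\ell,\pi_{t,\ell}(\gamma)]$, for each $1\le t\le T$, each line $\ell$ in the direction of instruction $t$, and each claim $\gamma$ on $\ell$.
3. **Accept:** $[T,\ell,\gamma]$, for each line $\ell$ of direction $1$ and each claim $\gamma$ on $\ell$ with $X=1$.
4. **Unit:** $e_\omega$, for each $\omega\in\Omega$.

There are $1+(T+1)q^{m+4}\le N$ rows and at most $(T+3)q^{m+5}\le N$ columns. Every entry is computable from its indices in space $\mathrm{poly}(m,\log q)$.

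**Lemma 6.** Let $\kappa=(T+2)q^{m-1}$.

(a) The vector $qe_*$ is a sum of $q+1$ distinct columns of $A$.

(b) If the circuit accepts, then $q^me_*$ is a sum of $\kappa$ distinct columns of $A$.

(c) If the circuit rejects, there is a vector $\phi$ with $\phi_*=1$ such that all entries of $A^\top\phi$ lie in $\{-1,0,1\}$ and at most $3q^3\kappa$ of them are nonzero.

*Proof.* For (a), add $q$ unit columns to one start column.

For the other parts, let $u_t=\sum_{z\in\mathbb F^m}e_{(t,z,c_t(z))}$. For *every* direction, $u_t$ is the sum of $[t,\ell,c_t|_\ell]$ over the lines of that direction.

(b) The start columns sum to $q^me_*-u_0$. By (3), the step columns at time $t$ with $\gamma=c_{t-1}|_\ell$ sum to $u_{t-1}-u_t$. Since $X_T=1$, the vectors $[T,\ell,c_T|_\ell]$ of direction $1$ are accept columns, and they sum to $u_T$. These $T+2$ groups of $q^{m-1}$ columns telescope to $q^me_*$.

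(c) Take $\phi=e_*+\sum_tu_t$. Then $\langle\phi,[t,\ell,\gamma]\rangle$ counts the points of $\ell$ at which $\gamma$ agrees with $c_t$. It equals $q$ if $\gamma=c_t|_\ell$, and it lies in $\{0,1\}$ otherwise. For fixed $t$ and $\ell$, it equals $1$ for exactly $q(q^2-1)<q^3$ claims.

We compute the inner product of $\phi$ with each kind of column.

- A start column gives $q-q=0$.
- An accept column gives $0$, because $X_T=0$.
- For a step column, (3) shows that $\gamma=c_{t-1}|_\ell$ if and only if $\pi_{t,\ell}(\gamma)=c_t|_\ell$. So the two counts are either both $q$ or both in $\{0,1\}$. Their difference lies in $\{-1,0,1\}$, and it is nonzero for at most $2q^3Tq^{m-1}\le 2q^3\kappa$ columns.
- A unit column gives $0$ or $1$. Exactly $(T+1)q^m\le q^3\kappa$ of them give $1$. ∎

### 4.2 Proof of Theorem 1

Let $D$ be the diagonal matrix with $De_*=e_*$ and $De_\omega=Ne_\omega$. For each column $a_i$ of $A$, put $v_i=Da_i$. This is an integer instance of size $N$.

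*Upper bounds.* Suppose $\tau e_*=\sum_{i\in J}a_i$. Applying $D$ gives $\tau e_*=\sum_{i\in J}v_i$, so by Cauchy–Schwarz

$$e_*e_*^\top\preceq\frac{|J|}{\tau^2}\sum_{i\in J}v_iv_i^\top .$$

Giving weight $N^{-2}$ to each vector $Ne_\omega$ covers $I-e_*e_*^\top$, at total cost at most $1/N\le q^{-2}$. Thus

$$\mathrm{cov}(v)\le(|J|/\tau)^2+q^{-2}.$$

By Lemma 6(a) and $q\ge5$, we always have $\mathrm{cov}(v)\le2$. By Lemma 6(b),

$$\text{the circuit accepts}\ \Longrightarrow\ \mathrm{cov}(v)\le\Big(\frac{T+3}{q}\Big)^2. \tag{4}$$

*Lower bound.* Suppose the circuit rejects, and put $y=D^{-1}\phi$. Then $y_*=1$ and $|\langle v_i,y\rangle|=|\langle a_i,\phi\rangle|\le1$. Every feasible $x$ therefore satisfies

$$1\le\|y\|_2^2\le\sum_ix_i\langle v_i,y\rangle^2\le\sum_ix_i .$$

So $\mathrm{cov}(v)\ge1$.

*Parameters.* Fix an integer $k\ge2$ with $k/(k+1)>1-\delta$. Let $q$ be the least prime with $q\ge2^{m^k}$. It is at most $2^{m^k+1}$ and can be found by trial division in space $\mathrm{poly}(m)$.

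Now $\log N=\Theta(m^{k+1})$ and $\log T=O(m)$. So for every fixed $c>0$,

$$\log\frac{q^c}{T+3}=\Theta(m^k)=\omega\big((\log N)^{1-\delta}\big). \tag{5}$$

Taking $c=1$ in (5), the bound (4) gives the stated gap. The whole reduction uses space $\mathrm{poly}(m)=\mathrm{polylog}(S)$. ∎

### 4.3 Proof of Corollary 2

We use the standard fact that uniform parallel depth and deterministic space are polynomially related, when both are at least logarithmic [Bor77].

Given an instance from Theorem 1, put $P_i=4$ and $C_i=v_iv_i^\top$. The width and the bit length are $N^{O(1)}$, so the assumed solver can be simulated in space $\mathrm{polylog}(N)=\mathrm{polylog}(S)$.

If the circuit accepts, then $\mathrm{cov}(v)\le1/4$. So (1) is feasible and the solver must return a vector.

If the circuit rejects, a returned vector $x$ would satisfy $C(2x)\succeq I$ and $\sum_i2x_i\le1/2$. This contradicts $\mathrm{cov}(v)\ge1$, so the solver must report infeasibility.

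Simulate the solver, recomputing each bit of its input on demand. This evaluates the circuit in polylogarithmic space, so $\mathsf P\subseteq\mathsf{polyL}$. Padding a language in $\mathsf{DTIME}(2^{n^k})$ to length $2^{n^k}$ then places it in $\mathsf{PSPACE}$.

For the converse, the ellipsoid method gives a polynomial-time $\varepsilon$-solver. It approximately maximizes the concave function $\lambda_{\min}(C(x))$ over the convex body $\{x\ge0:P(x)\preceq I\}$. If $\mathsf P\subseteq\mathsf{polyL}$, each output bit of this solver is computable in polylogarithmic space, and hence in polylogarithmic depth with quasi-polynomial work. ∎

*Remarks.* The reduction is deterministic. A randomized solver would therefore evaluate all circuits in randomized polylogarithmic depth.

If we instead take $q$ to be the least prime above $2(T+3)$, the gap is still at least $4$ and $\log N=O(\log^2S)$. So even a $1/2$-solver of depth $2^{o(\sqrt{\log N})}$ would evaluate circuits of size $S$ in space $S^{o(1)}$.

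### 4.4 Proof of Theorem 3

Take $A$ and $q$ as in the proof of Theorem 1, and let $b=q^me_*$. The system $Aw=b$ is solvable by Lemma 6(a). Let

$$\mu=\min\{\|w\|_p:Aw=b\},\qquad \nu=\min\{\|A^\top y\|_{p'}:y_*=1\}.$$

Eliminating $y_*$ puts $\nu$ in the form $\min_y\|By-c\|_{p'}$. For feasible $w$ and $y$ we have $q^m=\langle A^\top y,w\rangle$, so Hölder's inequality gives $\mu\nu\ge q^m$.

- If the circuit accepts, Lemma 6(b) gives $\mu\le\kappa^{1/p}$, and hence $\nu\ge q^m\kappa^{-1/p}$.
- If the circuit rejects, Lemma 6(c) gives $\nu\le(3q^3\kappa)^{1/p'}$, and hence $\mu\ge q^m(3q^3\kappa)^{-1/p'}$.

For each of $\mu$ and $\nu$, these explicit bounds are separated by the factor

$$\frac{q^m}{\kappa\,(3q^3)^{1/p'}}\ \ge\ \frac{q^{1-3/p'}}{3(T+2)} .$$

Apply (5) with $c=1-3/p'>0$. ∎

## 5. The algorithm

Notation in this section is independent of Sections 3 and 4.

### 5.1 Two one-step inequalities

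Part (b) of the next lemma is a matrix form of the energy-increase inequality used in [EV19, ENV25].

**Lemma 7.** Let $0<\eta\le1$.

(a) If $H$ is symmetric and $0\preceq\Delta\preceq\eta I$, then

$$\ln\operatorname{tr}e^{H+\Delta}-\ln\operatorname{tr}e^H\le(1+\eta)\frac{\langle\Delta,e^H\rangle}{\operatorname{tr}e^H}.$$

(b) If $0\preceq\Delta\preceq\eta Q$ and $V$ is the minimizer in (2), then

$$\mathcal E_W(Q+\Delta)-\mathcal E_W(Q)\ge\frac{\langle\Delta,VV^\top\rangle}{1+\eta}.$$

*Proof.* (a) Combine the Golden–Thompson inequality $\operatorname{tr}e^{H+\Delta}\le\operatorname{tr}(e^He^\Delta)$ with $e^\Delta\preceq I+(1+\eta)\Delta$ and $\ln(1+s)\le s$.

(b) On $[0,\eta]$ we have $(1+s)^{-1}\le1-s/(1+\eta)$. Applying this to $Q^{-1/2}\Delta Q^{-1/2}$ gives

$$(Q+\Delta)^{-1}\preceq Q^{-1}-\frac{Q^{-1}\Delta Q^{-1}}{1+\eta}.$$

Let $\mathcal E\le\mathcal E'$ be the old and new energies. Taking the inner product with $W$ gives

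$$\frac1{\mathcal E}-\frac1{\mathcal E'}\ge\frac{\langle\Delta,VV^\top\rangle}{(1+\eta)\mathcal E^2}.$$

Multiply by $\mathcal E\mathcal E'\ge\mathcal E^2$. ∎

### 5.2 Maximizing the energy under a packing constraint

**Proposition 8.** Let $0<\eta\le1/40$ and $n,d\ge2$. Put $r=\min(n,d)$ and $\Lambda=\ln(nd/\eta)$. Let $P_i,Q_i\succeq0$ have dimension at most $n$, with $\|P_i\|=1$. Suppose some $x^*\ge0$ satisfies $P(x^*)\preceq I$ and $Q(x^*)\succeq I$.

Given $W\succeq0$ of trace $1$, we can find $\hat x>0$ with

$$P(\hat x)\preceq I,\qquad\mathcal E_W(Q(\hat x))\ge1-8\eta$$

in $O(r^{1/3}\eta^{-3}\Lambda^2)$ iterations. If $W$ and all the $Q_i$ commute, the procedure takes $O(\eta^{-4}\Lambda^3)$ iterations.

*Proof.* Set

$$K=\frac{50\Lambda}{\eta},\qquad\alpha=\frac{\eta}{2K},\qquad L=\Big\lceil\frac{6\Lambda}{\alpha}\Big\rceil,\qquad\theta=1-4\eta .$$

At a point $x>0$, let $\mathcal E=\mathcal E_W(Q(x))$ and let $V$ be the minimizer in (2). Define

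$$\Phi=\ln\operatorname{tr}e^{P(x)},\qquad p_i=\frac{\langle P_i,e^{P(x)}\rangle}{\operatorname{tr}e^{P(x)}},\qquad g_i=\langle Q_i,VV^\top\rangle,\qquad\sigma_i=\min\Big\{\frac1{x_i},\langle Q_i,Q(x)^{-1}\rangle\Big\}.$$

Note that $VV^\top=\mathcal E^2Q(x)^{-1}WQ(x)^{-1}$. The procedure is as follows.

> **Start.** Set $x_i=1/d$ for all $i$.
>
> **Warm-up.** Repeat $2L$ times: multiply by $1+\alpha$ every $x_i$ with $\sigma_i>rp_i$. Then fix $w_i=1+\sigma_i$, using the resulting point $x$.
>
> **Main loop.** While $\Phi<K$ and $\mathcal E<K$:
> 1. Let $B=\{i:g_i>\theta p_i\}$, and choose $j\in B$ maximizing $g_j/w_j$.
> 2. Add to $x$ the vector $\xi=\alpha\sum_{i\in B}x_ie_i+\dfrac{\eta}{2w_j}e_j$.
>
> **Output** $\hat x=x/\Phi$.

**Step 1: basic facts.** Since $\|P_i\|=1$, we have $x_i^*\le1$. So $x\ge x^*/d$ throughout, which gives $Q(x)\succeq I/d$ and $\mathcal E\ge1/d$.

Any $V'$ with $\langle W^{1/2},V'\rangle=1$ has $\|V'\|_F\ge1$. The assumptions on $x^*$ therefore give

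$$\langle p,x^*\rangle\le1,\qquad\sum_ix_i^*\langle Q_i,V'V'^\top\rangle\ge1. \tag{6}$$

In particular $\langle g,x^*\rangle\ge1$, so $B$ is never empty.

The definition of $\sigma_i$ gives three further facts: $Q_i\preceq\sigma_iQ(x)$; $\sum_ix_i\sigma_i\le r$; and $\sigma_i$ does not increase as $x$ grows.

**Step 2: the potential in the warm-up.** Initially $\Phi\le1+\ln n$. While $\Phi\le K$, a warm-up step adds to $P(x)$ a matrix of norm at most $\alpha K\le\eta$. By Lemma 7(a), it raises $\Phi$ by at most $2\alpha\sum_ix_i\sigma_i/r\le2\alpha$. By induction, throughout the warm-up,

$$\Phi\le1+\ln n+4\alpha L\le2+25\Lambda\le\eta K. \tag{7}$$

**Step 3: the invariant.** In the main loop, $P_j\preceq w_jI$ and $Q_j\preceq w_jQ(x)$. Hence

$$P(\xi)\preceq(\alpha K+\eta/2)I=\eta I,\qquad Q(\xi)\preceq(\alpha+\eta/2)Q(x)\preceq\eta Q(x).$$

Write $\Delta\mathcal E$ and $\Delta\Phi$ for the changes in one iteration. Since $\xi$ is supported on $B$, Lemma 7 gives

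$$\Delta\mathcal E\ge\frac{\langle g,\xi\rangle}{1+\eta}\ge\frac{\theta\langle p,\xi\rangle}{1+\eta}\ge\frac{\theta}{(1+\eta)^2}\,\Delta\Phi\ge(1-6\eta)\,\Delta\Phi. \tag{8}$$

This is the analogue of the invariant of [ENV25], with the soft maximum $\Phi$ in place of a norm of the weights.

Each iteration raises $\Phi$ by at most $1$, so $\Phi\le K+1$ always. At termination, either $\mathcal E\ge K$, or $\Phi\ge K$. In the second case, (7) and (8) give $\mathcal E\ge(1-6\eta)(1-\eta)K$.

The energy is homogeneous in $x$, and $\|P(x)\|\le\Phi$. So the output satisfies $P(\hat x)\preceq I$ and has energy at least $(1-7\eta)K/(K+1)\ge1-8\eta$.

**Step 4: two counting bounds.** We always have $1/d\le x_i\le\|P(x)\|\le2K$. Since $\Lambda>5$, we also have $(1+\alpha)^L\ge e^{3\Lambda}\ge2dK$. Each update multiplies a coordinate by at least $1+\alpha$, so

$$\text{each coordinate is updated at most }L\text{ times in total.} \tag{9}$$

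In particular, each $i$ is left unchanged in at least $L$ of the $2L$ warm-up steps. In each such step $t$, we have $w_i-1\le\sigma_i^t\le rp_i^t$. Hence

$$w_i-1\le\frac rL\sum_{t=1}^{2L}p_i^t ,$$

and (6) gives $\sum_ix_i^*(w_i-1)\le2r$. Moreover $\sum_ix_i^*\le d$ and $\sum_ix_i^*\le\operatorname{tr}P(x^*)\le n$. Therefore

$$\langle w,x^*\rangle\le3r. \tag{10}$$

**Step 5: the general iteration bound.** Suppose the loop condition still holds after $2R$ main iterations. Let $\tau_t=\max_{i\in B_t}g_i^t/w_i$.

Keeping only the last term of $\xi$ in the first inequality of (8) shows that iteration $t$ raises the energy by at least $\eta\tau_t/4$. The energy is still below $K$, so $\sum_t\tau_t\le4K/\eta$. Hence there is a set $J$ of $R$ iterations with $\tau_t\le4K/(\eta R)$.

Let $\bar V=\frac1R\sum_{t\in J}V_t$, so that $\langle W^{1/2},\bar V\rangle=1$. For each $i$, the function $|V|_i=\langle Q_i,VV^\top\rangle^{1/2}$ is a seminorm, and $|V_t|_i=\sqrt{g_i^t}$.

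If $i\notin B_t$, then $g_i^t\le\theta p_i^t$. If $i\in B_t$, then $g_i^t\le\tau_tw_i$, and by (9) this case occurs at most $L$ times. Thus

$$|\bar V|_i\le\frac1R\sum_{t\in J}\sqrt{\theta p_i^t}+\frac LR\sqrt{\frac{4Kw_i}{\eta R}} .$$

Take the $x^*$-weighted Euclidean norm over $i$. The triangle inequality, (6) and (10) give

$$1\le\Big(\sum_ix_i^*|\bar V|_i^2\Big)^{1/2}\le\sqrt\theta+\frac LR\sqrt{\frac{12rK}{\eta R}} .$$

Since $\sqrt\theta\le1-2\eta$, it follows that

$$R^3\le\frac{3rKL^2}{\eta^3}=O(r\Lambda^5\eta^{-8}).$$

Adding the $2L=O(\Lambda^2\eta^{-2})$ warm-up steps gives the first bound.

**Step 6: the commuting case.** Now $g_i/\mathcal E^2=\langle Q_i,WQ(x)^{-2}\rangle$. Diagonalizing all these matrices simultaneously shows that this quantity does not increase as $x$ grows.

Consider a window of $R=\lceil L/\eta\rceil$ consecutive main iterations. Suppose the energy grows by a factor of at most $1+\eta$ over the window, and let $g$ be the vector used in its last iteration.

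By (9), each $i$ lies outside $B_t$ in at least $(1-\eta)R$ iterations of the window. In each of these,

$$g_i\le(1+\eta)^2g_i^t\le(1+\eta)^2\theta p_i^t .$$

So $(1-\eta)Rg_i\le(1+\eta)^2\theta\sum_tp_i^t$, where $t$ ranges over the window. Multiply by $x_i^*$, sum over $i$, and apply (6). This gives $1-\eta\le(1+\eta)^2(1-4\eta)$, which is false.

Every window therefore multiplies the energy by more than $1+\eta$. The energy lies in $[1/d,K)$ while the loop runs, so there are $O(\Lambda/\eta)$ disjoint windows. The total is $O(\Lambda^3\eta^{-4})$ iterations. ∎

### 5.3 Proof of Theorem 4

The constraint $C(x)\succeq I$ is equivalent to $(I+C(x))^{-1}\preceq\frac12I$. The left side lies between $0$ and $I$ whatever the width is. We apply matrix multiplicative weights [AK07] to this form of the constraint.

First suppose that (1) has a solution $x^*$. Rescale the variables so that $\|P_i\|=1$, and put $\eta=\varepsilon/40$. Add a variable $x_0$, and enforce $x_0\le1$ by a new $1\times1$ diagonal block in the packing constraint. Set $Q_0=I/2$ and $Q_i=C_i/2$. Then $(1,x^*)$ satisfies the hypothesis of Proposition 8, with $n+1$ and $d+1$ in place of $n$ and $d$.

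For any $W$, the proposition returns $(x_0,x)$ with $P(x)\preceq I$ and $Q(x_0,x)\preceq(I+C(x))/2$. By (2),

$$\langle W,(I+C(x))^{-1}\rangle\le\frac1{2(1-8\eta)}. \tag{11}$$

Let $H=\lceil\eta^{-2}\ln(2n)\rceil$. For $k=1,\dots,H$, obtain such a vector $x^k$ for

$$W_k=\frac{\exp(\eta\sum_{s<k}M_s)}{\operatorname{tr}\exp(\eta\sum_{s<k}M_s)},\qquad\text{where } M_s=(I+C(x^s))^{-1}.$$

Let $\bar M$ and $\bar x$ be the averages of the $M_k$ and the $x^k$. Since $0\preceq M_k\preceq I$, Lemma 7(a) and (11) give

$$\eta H\lambda_{\max}(\bar M)\le\ln\operatorname{tr}e^{\eta H\bar M}\le\ln n+\frac{(1+\eta)\eta H}{2(1-8\eta)} .$$

Hence

$$\lambda_{\max}(\bar M)\le\eta+\frac{1+\eta}{2(1-8\eta)}\le\frac{1+14\eta}{2}.$$

Matrix inversion is operator convex, so $(I+C(\bar x))^{-1}\preceq\bar M$. Therefore

$$C(\bar x)\succeq\Big(\frac2{1+14\eta}-1\Big)I\succeq(1-28\eta)I\succeq(1-\varepsilon)I .$$

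Also $P(\bar x)\preceq I$ by averaging.

If the $C_i$ commute, then every $W_k$ commutes with them. Multiplying the two bounds of Proposition 8 by $H$ gives the two iteration counts.

On an arbitrary instance, run the algorithm with this iteration budget and check its output. Report infeasibility if some set $B$ is empty, the budget is exceeded, or the check fails. We have shown that none of these happens on a feasible instance. ∎

## 6. What is not proved

The reduction has quasi-polynomial size. It refutes width-independent parallel solvers under $\mathsf{EXP}\ne\mathsf{PSPACE}$, but we do not know whether $\mathsf P\ne\mathsf{NC}$ alone refutes those with polynomial work. It does not exclude fast sequential algorithms.

A gap remains between the conditional depth lower bound $2^{\Omega(\sqrt{\log N})}$ and the cube-root upper bound. Theorem 3 does not cover exponents in $[3/2,3]$.
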